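\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{exam}[lemma]{Example}
\renewcommand{\theenumi}{\Roman{enumi}}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\cq}{{\cal Q}}
\newcommand{\divv}{\mathop{\rm div}}
\newcommand{\dist}{\mathop{\rm dist}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\begin{center}
{\Large\bf Flows and density for solenoidal vector fields}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $\Omega$ be an open subset of $\R^d$ whose volume grows at most
quadratically. We prove that each divergence-free vector field in
$W^{1,2}_0(\Omega)$ is a limit of smooth divergence-free fields with compact
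support in $\Omega$. Nothing is assumed about the boundary. Hence the two
standard definitions of the Stokes operator agree on every bounded open set,
and on every open subset of the plane. The growth exponent is optimal.
\end{abstract}

\section{Introduction}\label{S1}

Let $\Omega$ be an open subset of $\R^d$ with $d\geq2$. The Stokes operator on
$\Omega$ with no-slip boundary conditions is defined by restricting the
Dirichlet integral to a space of divergence-free vector fields. There are two
natural choices for this space. They agree if $\Omega$ is bounded and
Lipschitz, but Heywood \cite{Hey} found smooth unbounded domains for which
they differ. Whether they agree for all bounded open sets is a long-standing
question (see \cite{Tem}, Chapter~I, \S1, \cite{Gal}, Section~III.4, and
\cite{DW}). We show that they do. The two spaces are as follows.

First, let $V(\Omega)$ be the closure in $W^{1,2}(\R^d)^d$ of
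\[
C^\infty_{c,\sigma}(\Omega)=\{u\in C_c^\infty(\Omega)^d:\divv u=0\}.
\]
Secondly, set
\[
\widehat V(\Omega)=\{u\in W^{1,2}_0(\Omega)^d:\divv u=0\},
\]
where functions on $\Omega$ are extended by zero. Clearly
$V(\Omega)\subseteq\widehat V(\Omega)$. Write $B_\rho$ for the ball of radius
$\rho$ centred at the origin.

\begin{thm}\label{tmain}
Let $\Omega$ be an open subset of $\R^d$ such that
\begin{equation}\label{egrowth}
\liminf_{\rho\to\infty}\rho^{-2}\,|\Omega\cap B_\rho|<\infty .
\end{equation}
Then $V(\Omega)=\widehat V(\Omega)$. In particular the spaces are equal in
each of the following cases.
\begin{enumerate}
\item $\Omega$ is bounded or, more generally, has finite measure.
\item $d=2$.
\end{enumerate}
\end{thm}

The earlier results known to us all restrict the boundary. The Lipschitz case
is classical \cite{Tem} \cite{LS}, and Wang and Yang \cite{WY} treated bounded
domains with the segment property in dimensions two and three. In the plane
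one can work with a stream function. In this way \v{S}ver\'ak \cite{Sve}
obtained the equality for bounded sets whose complement has finitely many
components. Del Nin and Wu \cite{DW} extended this to complements which are
finite disjoint unions of closed sets, each connected or Ahlfors regular. They
also consider other Sobolev exponents and orders, which we do not.

The theorem and its proof have two applications to the Stokes system.

First, as Heywood observed, equality of the two spaces is a uniqueness
statement.

\begin{cor}\label{cunique}
Assume {\rm(\ref{egrowth})} and let $\alpha\geq0$. If
$u\in W^{1,2}_0(\Omega)^d$ and a distribution $q$ satisfy
$\alpha u-\Delta u+\nabla q=0$ and $\divv u=0$ in $\Omega$, then $u=0$.
\end{cor}

Indeed $\alpha(u,v)+(\nabla u,\nabla v)=0$ for all $v\in V(\Omega)$, and the
theorem allows the choice $v=u$.

Secondly, the Stokes system is stable under every perturbation of the domain
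under which the scalar Dirichlet problem is stable. Closed subspaces $X_k$ of a
Hilbert space converge to $X$ in the sense of Mosco if each element of $X$ is
a norm limit of elements $x_k\in X_k$, and each weak limit point of a bounded
sequence $x_k\in X_k$ lies in $X$.

\begin{thm}\label{tstab}
Let $\Omega,\Omega_1,\Omega_2,\ldots$ be open subsets of a fixed ball. If
$W^{1,2}_0(\Omega_k)$ converges to $W^{1,2}_0(\Omega)$ in the sense of Mosco,
then $V(\Omega_k)$ converges to $V(\Omega)$ in the same sense.
\end{thm}

We prove this in Section~\ref{S5}, where we also show that the exponent in
(\ref{egrowth}) cannot be increased.

The difficulty in Theorem~\ref{tmain} is that a cut-off destroys the condition
$\divv u=0$, and on a rough set the divergence need not have a bounded right
inverse with which to restore it. Our approach shares the theme of zero flux with the work of ter Elst,
Robinson and Sikora \cite{ERS}. They decide a question about a second-order
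operator by examining the invariant sets of first-order flows, and they relate
invariance to zero flux. We regard $u$ itself as a flow, between the members of
a partition of unity. No flux escapes through the boundary, so a set which the
flow cannot leave is also one which it cannot enter. This forces the flow to be
a sum of closed loops, and we approximate $u$ by keeping finitely many of them.
In \cite{ERS} the flux is computed by the Gauss--Green theorem on a Lipschitz
boundary. Here a Hardy inequality, valid for all open sets, takes its place
(Section~\ref{S2}). That inequality does not see the parts of the complement
which have small capacity. The loops are steered around these parts one scale
at a time, by a second flux argument (Section~\ref{S3}). The two ingredients
are combined in Section~\ref{S4}.

\section{Capacity estimates}\label{S2}

This section separates the thick parts of $K=\R^d\setminus\Omega$ from the thin
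ones and gives a Hardy inequality for the former.

From now on distances are measured in the maximum norm. We fix an odd integer
$A\geq21$, depending only on $d$, which is large enough for the arguments of
Section~\ref{S3}. Constants $c$ depend only on $d$ and $A$, and constants $c_d$
are in addition independent of $A$. Both may change from line to line.

For $j\geq0$ set $\ell_j=A^{-j}$ and let $\cq_j$ be the family of closed cubes
$Q$ with side $\ell_j$ and centre $x_Q\in\ell_j\Z^d$. These are the cubes of
level $j$. Each is the union of $A^d$ cubes $S$ of level $j+1$, its children,
and we then write $S\prec Q$. The cube concentric with $Q$ and $t$ times as
large is denoted by $tQ$.

We measure $K$ by an effective conductance on the tree of cubes, as in
\cite{BP}. For $Q\in\cq_J$ set $\eta_J(Q)=1$ if $Q\cap K\neq\emptyset$ and
$\eta_J(Q)=0$ otherwise. Define $\eta_J$ on the levels $J-1,\ldots,0$ by
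\begin{equation}\label{erec}
\frac{\eta_J(Q)}{1-\eta_J(Q)}=A^{2-d}\sum_{S\prec Q}\eta_J(S).
\end{equation}
Then $\eta_{J+1}\leq\eta_J$. The limit $\eta=\lim\eta_J$ has values in $[0,1)$,
satisfies (\ref{erec}) at all levels and vanishes on cubes disjoint from $K$.
Call $Q$ {\em thick} if $\eta(Q)\geq1/2$ and {\em thin} otherwise.

The first lemma is a version of Maz'ya's capacitary Poincar\'e inequality
\cite{Maz}.

\begin{lemma}\label{lpoin}
If $u\in W^{1,2}_0(\Omega)$, $Q\in\cq_j$ and $1\leq t\leq5A$ then
\[
\eta(Q)\,\ell_j^{-2}\int_{tQ}|u|^2\leq c\int_{tQ}|\nabla u|^2 .
\]
\end{lemma}

\begin{proof}
We may assume $u\in C_c^\infty(\Omega)$. For $S\in\cq_i$ with $S\subseteq Q$
let $h(S)$ be the product of $1-\eta(R)$ over the cubes $R$ with
$S\subsetneq R\subseteq Q$, and set $\mu(S)=\ell_i^{d-2}\eta(S)h(S)$. Then
$\mu(R)=\sum_{S\prec R}\mu(S)$ by (\ref{erec}). Let $\mu_i$ be the function on
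$Q$ which equals $\mu(S)/|S|$ on each $S\in\cq_i$, and set
$H_i=\sum_{S\in\cq_i}\mu(S)h(S)$. Then
\[
\ell_i^2\,\|\mu_i\|_2^2=\sum_{S\in\cq_i}\mu(S)\eta(S)h(S)=H_i-H_{i+1}.
\]
Moreover $(\mu_i,\mu_m)=\|\mu_i\|_2^2$ if $m\geq i$. Hence
$\|\sum_{i\geq j}\ell_i\mu_i\|_2^2\leq cH_j=c\,\mu(Q)$.

Write $u_S$ for the mean of $u$ over $S$. If $S\prec R\in\cq_i$ then
$|u_S-u_R|\leq c\,\ell_i|R|^{-1}\int_R|\nabla u|$. So
$|\int u\,(\mu_{i+1}-\mu_i)|\leq c\,\ell_i\int\mu_i|\nabla u|$. But
$\int u\,\mu_i=0$ for large $i$, since $\mu_i$ is carried by cubes which meet
$K$. Summation gives
$\mu(Q)|u_Q|\leq c\,\mu(Q)^{1/2}\|\nabla u\|_{L_2(Q)}$, that is,
$\eta(Q)\ell_j^{d-2}|u_Q|^2\leq c\int_Q|\nabla u|^2$. Now apply the Poincar\'e
inequality to $u-u_Q$ on $tQ$.
\end{proof}

Let $F_j$ be the set of centres of the thick cubes of level $j$ and define
\[
\chi_j(x)=1\wedge\big(\ell_j^{-1}\dist(x,F_j)-2A\big)_+ .
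\]
Thick cubes meet $K$. So on each compact subset of $\Omega$ one has $\chi_j=1$
for all large $j$. The next proof adapts Wannebo's weight argument \cite{Wan}.

\begin{prop}\label{phardy}
If $u\in W^{1,2}_0(\Omega)$ then
\[
\sum_{j\geq0}\ell_j^{-2}\int_{\{\chi_j<1\}}|u|^2\leq c\,\|\nabla u\|_2^2 .
\]
\end{prop}

\begin{proof}
For thick $Q\in\cq_j$ set $\psi_Q(x)=1\wedge(2A+2-\ell_j^{-1}|x-x_Q|)_+$. Let
$n_j$ be the sum of $\psi_Q^4$ over these cubes. On $\Omega$ define
\[
N_j=\sum_{i\leq j}n_i,\qquad N=\sum_{i\geq0}n_i,\qquad
W=\max_{i\geq0}\ell_i^{-2}n_i .
\]
Locally in $\Omega$ only finitely many $n_i$ are non-zero.

First, $n_i\leq c$ and $|\nabla n_i|\leq c\,\ell_i^{-1}n_i^{3/4}$ by bounded
overlap. Therefore
\[
|\nabla N|\leq c\sum_i\ell_i^{-1}(1\wedge\ell_i^2W)^{3/4}\leq c\,W^{1/2}.
\]
If the maximum defining $W(x)$ is attained at $j$ then
$n_i(x)\leq c\,\ell_i^2/\ell_j^2$ for all $i$, so $N(x)\leq N_j(x)+c$.
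Consequently $We^{\beta N}\leq c\sum_j\ell_j^{-2}n_je^{\beta N_j}$, uniformly
for $\beta\in(0,1]$.

Secondly, let $v$ be Lipschitz with compact support in $\Omega$. Apply
Lemma~\ref{lpoin} on the cubes $\{\psi_Q^4\geq s\}$ and integrate over
$s\in(0,1)$. This gives
$\ell_j^{-2}\int\psi_Q^4|v|^2\leq c\int\psi_Q^4|\nabla v|^2$. The oscillation
of $N_j$ on the support of $\psi_Q$ is at most $c$. Hence
\[
\int|v|^2We^{\beta N}\leq c\int|\nabla v|^2\sum_jn_je^{\beta N_j}
\leq c\,\beta^{-1}\int|\nabla v|^2e^{\beta N},
\]
where we used $\beta n_je^{\beta N_j}\leq c\,(e^{\beta N_j}-e^{\beta N_{j-1}})$.

Finally let $u\in C_c^\infty(\Omega)$ and take $v=u\,e^{-\beta N/2}$. Then
\[
\int|u|^2W\leq c\,\beta^{-1}\int|\nabla u|^2+c\,\beta\int|u|^2W ,
\]
and the last term is absorbed if $\beta$ is small. Since $n_j\geq1$ where
$\chi_j<1$, the sum of $\ell_j^{-2}$ over the $j$ with $\chi_j(x)<1$ is at most
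$2W(x)$. Fatou's lemma extends the resulting estimate to $W^{1,2}_0(\Omega)$.
\end{proof}

We also need to know that a long run of thin cubes rarely ends in a thick one.

\begin{lemma}\label{lsparse}
Let $Q\in\cq_j$ and $i>j$. The set of $x\in Q$ such that $\chi_i(x)<1$ and
$\chi_m(x)>0$ for all $m\in\{j,\ldots,i-1\}$ has measure at most
$c\,4^{j-i}|Q|$.
\end{lemma}

\begin{proof}
Such an $x$ is within $(2A+1)\ell_i$ of the centre of a thick cube $S\in\cq_i$.
For $j\leq m<i$ the centre of the ancestor of $S$ of level $m$ is within
$2A\ell_m$ of $x$. So this ancestor is thin, and there are at most $c$
possibilities for the one of level $j$. By (\ref{erec}) each thin cube $R$
satisfies $\sum_{R'\prec R}\eta(R')\leq2A^{d-2}\eta(R)$. Hence there are at
most $c\,(2A^{d-2})^{i-j}$ possibilities for $S$. Each accounts for a set of
measure at most $c\,\ell_i^d$, and $2A^{-2}\leq1/4$.
\end{proof}

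\section{Lattice flows}\label{S3}

The purpose of this section is to show that a divergence-free field which
avoids the thick cubes can be altered, at a controlled cost, so that it avoids
all of $K$.

A {\em flow} of level $j$ is a function $f$ on the oriented nearest-neighbour
edges of $\ell_j\Z^d$ with $f(x,y)=-f(y,x)$. Its divergence is
$(\divv f)(x)=\sum_yf(x,y)$, and $f$ is a {\em circulation} if $\divv f=0$. An
edge is regarded as located at its midpoint. For a function on the edges, or on
the cubes, of level $j$ we write
\[
\|f\|_{(j)}^2=\ell_j^{d-2}\sum|f|^2 .
\]

Flows are turned into vector fields by divergence-conforming splines (see
\cite{BSV}). For $x\in\ell_j\Z^d$ let
$\varphi_x(y)=\prod_k(1-|y_k-x_k|/\ell_j)_+$. We also denote this function by
$\varphi_Q$ if $Q\in\cq_j$ has centre $x$. With ${\bf e}_1,\ldots,{\bf e}_d$
the standard basis, set
\[
[f](y)=\sum_{k=1}^d\sum_xf(x,x+\ell_j{\bf e}_k)\,{\bf e}_k
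\int_0^1\varphi_x(y-t\ell_j{\bf e}_k)\,dt .
\]
This field is locally Lipschitz and
$\divv[f]=\ell_j^{-1}\sum_x(\divv f)(x)\,\varphi_x$. In particular $[f]$
determines $\divv f$. Define a flow $\Sigma f$ of level $j+1$ by
\[
(\Sigma f)(y,y+\ell_{j+1}{\bf e}_k)=A^{-1}\sum_{m=0}^{A-1}\sum_x
\varphi_x(y-m\ell_{j+1}{\bf e}_k)\,f(x,x+\ell_j{\bf e}_k).
\]
On splitting the integral into $A$ equal parts and interpolating on the finer
lattice one finds $[\Sigma f]=[f]$. Since $\sum_x\varphi_x=1$, the number
$|(\Sigma f)(e)|$ is at most the maximum of $|f|$ within distance $2\ell_j$
of~$e$.

For vector fields put
$\tn{v}_n^2=\|\nabla v\|_2^2+\ell_n^{-2}\|v\|_2^2$.

\begin{lemma}\label{lnorm}
If $f_j$ is a flow of level $j$ for each $j\geq n$ then
$\tn{\sum_j[f_j]}_n^2\leq c\sum_j\|f_j\|_{(j)}^2$.
\end{lemma}

\begin{proof}
At level $0$ each component of the Fourier transform of $[f]$ is a periodic
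function, with the values of $f$ as Fourier coefficients, times a function
bounded by $c\prod_k(1+|\xi_k|)^{-2}$. Periodization and scaling give
$\|(-\Delta)^{s/2}[f_j]\|_2\leq c\,\ell_j^{1-s}\|f_j\|_{(j)}$ for
$0\leq s\leq5/4$. The case $s=0$ bounds the $L_2$-term. The cases $s=5/4$ and
$s=3/4$ give
$|(\nabla[f_i],\nabla[f_j])|\leq cA^{(i-j)/4}\|f_i\|_{(i)}\|f_j\|_{(j)}$ for
$i\leq j$, and this bounds the gradient.
\end{proof}

The next lemma is the central step. A flow can be slowed down, or stopped, on a
sparse set of edges while its local maximum increases only slightly. An
increase by a fixed factor would be useless, because the lemma will be applied
at arbitrarily many successive levels. Set $\varepsilon=A^{3/2-d}$ and let
$U(e)$ be the closed ball of radius $A$ about the edge $e$ of $\Z^d$.

\begin{lemma}\label{lstep}
Let $f$ be a finitely supported flow on $\Z^d$ and $\tau$ a function from the
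unoriented edges into $[0,1]$. Define
\[
\omega(e)=\max_{U(e)}|f|,\qquad a(e)=\sum_{o\in U(e)}\tau(o)\,\omega(o),\qquad
s(e)=\varepsilon\,a(e)+A\max_{U(e)}|\divv f| .
\]
Assume the following.
\begin{enumerate}
\item\label{lstep-1} If $\tau(e)=1$ then $\divv f=0$ on $U(e)$.
\item\label{lstep-2} If $\omega(e)>0$ then
$\sum_{o\in U(e)}\tau(o)\leq\varepsilon^{-1}$.
\end{enumerate}
Then there is a circulation $z$ such that $|z|\leq8a+s$ and
$|f+z|\leq(1-\tau)\,\omega+s$ on all edges, and $f+z=0$ on the edges with
$\tau=1$.
\end{lemma}

\begin{proof}
Put $s'=s$ where $\tau<1$ and $s'=0$ where $\tau=1$. On oriented edges define
\[
h=(8a+s)\wedge\big((1-\tau)\,\omega+s'-f\big).
\]
We need a circulation with $z\leq h$. The flow $-\tau f$ satisfies this
inequality, so $h(x,y)+h(y,x)\geq0$. Moreover $h$ is finitely supported. In
this situation Hoffman's circulation theorem (\cite{Sch}, Theorem~11.2) states
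that $z$ exists if and only if
\begin{equation}\label{ecut}
\sum_{e\in\partial E}h(e)\geq0\qquad\mbox{for all }E\subseteq\Z^d,
\end{equation}
where $\partial E$ is the set of oriented edges leaving $E$. Fix $E$. We verify
(\ref{ecut}) in four steps.

First, we coarsen $E$. Set $B=A^{1-1/(8d)}$ and
$L=\lfloor A^{1-1/(4d)}\rfloor$. As $A\to\infty$ the quantities $L/B$,
$A^{-1}B\log(1/\varepsilon)$ and $\varepsilon^{-1}L^{1-d}$ tend to zero, and we
take them to be as small as required. Partition $\Z^d$ into cubical blocks $P$
of $L^d$ points. Let $P^*$ be the convex hull of $P$ and its $3^d-1$
neighbours, and $n(P)$ the number of edges of $\partial E$ in $P^*$. Let $E'$ be
the union of the blocks which have more than half their points in $E$. Call $P$
{\em mixed} if $P^*$ contains both a block in $E'$ and a block outside $E'$.
The discrete $\ell_1$-Poincar\'e inequality, on $P$ and on $P^*$, gives
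\begin{equation}\label{eiso}
|(E\triangle E')\cap P|\leq c_dL\,n(P),\qquad\mbox{and}\qquad
L^{d-1}\leq c_d\,n(P)\ \mbox{ if $P$ is mixed.}
\end{equation}
Call an edge {\em near} if it is within distance $A/2$ of a mixed block, and
{\em far} otherwise. For each far edge $o$ with $\omega(o)>0$ set
$\zeta_o(x)=(e^{-|x-o|/B}-\varepsilon)_+$. This function vanishes at distance
$A/4$ or more from $o$. Define
\[
T=4\max_o\tau(o)\,\zeta_o,\qquad t=1\wedge T,
\]
an empty maximum being zero. Put $\beta=h+tf+2\tau\omega$ on near edges and
$\beta=h+tf$ on far edges. Then
\begin{equation}\label{esplit}
\sum_{\partial E}h\geq\sum_{\partial E}\beta
-2\sum_{o\ {\rm near}}\tau(o)\,\omega(o)-\sum_{\partial E}tf .
\end{equation}

Secondly, we bound $\beta$ from below. For a block $P$ let $f_P$ be the maximum
of $|f|$ on $P^*$, and $\tau_P$ the maximum of $\tau(o)$ over the $o$ for which
$\zeta_o$ does not vanish identically on $P^*$. For these $o$ one has
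$P^*\subseteq U(o)$. So on the edges in $P^*$
\[
f_P\leq\omega,\qquad f_P\,\tau_P\leq a,\qquad f_P\,t\leq4a .
\]
Therefore
\begin{equation}\label{ebeta}
\beta\geq(4a+s)\wedge\big((t\pm\tau)\,\omega+s'\big),
\end{equation}
with the upper sign on near edges and the lower sign on far edges. On a far
edge with $\omega>0$ one has $T\geq3\tau$ and hence $t\geq\tau$. Thus
$\beta\geq s'\geq0$ everywhere.

Now suppose that $f_P>0$ and that $t$ is not identically $1$ on $P^*$. Since
$T$ has Lipschitz constant at most $4/B$, it follows that $T\leq3/2$ on $P^*$.
So the far edges in $P^*$ satisfy $\tau\leq t/2$ and $s'=s$. The second entry
in (\ref{ebeta}) is then at least $t\omega/2+s$, except on near edges with
$\tau=1$, where it equals $t\omega+\omega$. In all cases
\[
\beta\geq\tfrac12f_P\,(t+\varepsilon\tau_P)\qquad\mbox{on }P^*.
\]
On the other hand $|\nabla\zeta_o|\leq c_dB^{-1}(\zeta_o+\varepsilon)$. So the
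Lipschitz constant of $T$ on $P^*$ is at most
$c_dB^{-1}(\max_{P^*}T+\varepsilon\tau_P)$. Since $L/B$ is small and
$T\leq3t/2$, one may replace $\max_{P^*}T$ here by $\min_{P^*}t$. Hence
\begin{equation}\label{elip}
f_P\,{\rm Lip}(t|_{P^*})\leq c_dB^{-1}\min_{P^*}\beta .
\end{equation}
For the remaining blocks (\ref{elip}) is trivial.

Thirdly, let $o$ be a near edge with $\omega(o)>0$. There is a mixed block with
$P^*\subseteq U(o)$. By (\ref{eiso}) and Condition~\ref{lstep-2} at least
$4/\varepsilon$ edges of $\partial E$ in $U(o)$ have $\tau<1$. On each of these
$\beta\geq\varepsilon a$, and $\tau(o)\omega(o)$ is one of the terms of $a$.
Therefore
\[
2\sum_{o\ {\rm near}}\tau(o)\,\omega(o)\leq\tfrac12\sum_{\partial E}\beta .
\]

Finally, the edges of $\partial E'$ have their ends in mixed blocks, so $t$
vanishes on them. Hence the flow $tf$ has zero flux out of $E'$, and
\[
\Big|\sum_{\partial E}tf\Big|
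=\Big|\sum_E\divv(tf)-\sum_{E'}\divv(tf)\Big|
\leq c_dL\sum_Pn(P)\max_P|\divv(tf)|
\]
by (\ref{eiso}). Here
$\max_P|\divv(tf)|\leq\max_P|\divv f|+c_df_P\,{\rm Lip}(t|_{P^*})$. If
$\divv f$ does not vanish on $P$ then $\tau<1$ on $P^*$ by
Condition~\ref{lstep-1}, and so $\beta\geq s\geq A\max_P|\divv f|$ on $P^*$.
Together with (\ref{elip}) this gives
\[
\Big|\sum_{\partial E}tf\Big|\leq c_d\,\frac LB\sum_Pn(P)\min_{P^*}\beta
\leq c_d\,\frac LB\sum_{\partial E}\beta\leq\tfrac12\sum_{\partial E}\beta .
\]
Now (\ref{ecut}) follows from (\ref{esplit}).
\end{proof}

We next apply the lemma at each level in turn, using $\eta$ as the rate at
which the flow is slowed.

\begin{prop}\label{premove}
For $j\geq n$ let $g_j$ be a finitely supported flow of level $j$, with $g_j=0$
for large $j$. Suppose $v=\sum_j[g_j]$ is divergence-free. Set
$\nu_j=\divv\sum_{i=n}^j\Sigma^{j-i}g_i$ and
\[
m(Q)=\max_{20Q}|g_n|\quad(Q\in\cq_n),\qquad
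\lambda(Q)=\max_{20Q}\big(|g_{j+1}|\vee|\nu_{j+1}|\big)\quad(Q\in\cq_j,\ j\geq n).
\]
Assume the following.
\begin{enumerate}
\item\label{premove-1} $m$ and $\lambda$ vanish on thick cubes.
\item\label{premove-2} If $j>n$ then $\nu_j$ vanishes within distance
$(A+10)\ell_j$ of $F_j$.
\end{enumerate}
Then for each $\kappa>0$ there is a $w\in V(\Omega)$ such that
\[
\tn{w-v}_n^2\leq\kappa+c\,\|\eta^{1/2}m\|_{(n)}^2
+c\sum_{j\geq n}\|\lambda\|_{(j)}^2 .
\]
\end{prop}

\begin{proof}
The hypotheses only require a certain finite family of cubes to be thin. So if
$J$ is large they remain true when $\eta$ is replaced by $\eta_J$. Fix such a
$J$, larger than all $j$ with $g_j\neq0$. For the rest of the proof thick and
thin refer to $\eta_J$. Put $k=\eta_J/(1-\eta_J)$ on thin cubes and $k=0$ on
thick cubes. Then $k\leq1$.

First, we construct flows $f_n,\ldots,f_J$, and majorants $\overline m$ on the
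cubes of the same levels, such that $|f_j|\leq\overline m(Q)$ on $20Q$ for all
$Q\in\cq_j$ and $\overline m=0$ on thick cubes. Begin with $f_n=g_n$ and
$\overline m=m$. Given $f_j$ with $j<J$, set $f=\Sigma f_j+g_{j+1}$. Each step
will only add a circulation, so $\divv f=\nu_{j+1}$. Moreover
\begin{equation}\label{eM}
|f|\leq\overline m(Q)+\lambda(Q)\quad\mbox{on }16Q,\qquad Q\in\cq_j .
\end{equation}
In particular $f=0$ on $16Q$ if $Q$ is thick. For $S\in\cq_{j+1}$ put
$\tau_S=1$ if $S$ is thick and $\tau_S=\eta_J(S)$ otherwise. Let $\tau(e)$ be
the maximum of $\tau_S$ over the $S$ with $e\in20S$.

We apply Lemma~\ref{lstep} on $\ell_{j+1}\Z^d$, where $U(e)$ has radius
$\ell_j$. Its first condition follows from Condition~\ref{premove-2}. Note that
$20S\subseteq2Q$ if $S\prec Q$, and that $\tau_S\leq2\eta_J(S)$. By
(\ref{erec}) each thin $Q$ satisfies
\begin{equation}\label{etau}
\sum_{S\prec Q}\tau_S\leq2A^{d-2}k(Q).
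\end{equation}
If $\omega(e)>0$ then all $Q\in\cq_j$ with $e\in4Q$ are thin. Hence
$\sum_{U(e)}\tau\leq c_dA^{d-2}\leq\varepsilon^{-1}$, which is the second
condition. Let $z_{j+1}$ be the circulation given by the lemma and put
$f_{j+1}=f+z_{j+1}$.

For $Q\in\cq_j$ let $y(Q)$ be the sum of $k(R)\overline m(R)+\lambda(R)$ over
the $R\in\cq_j$ with centre in $6Q$. It follows from (\ref{eM}) and
(\ref{etau}) that on $2Q$
\begin{equation}\label{eas}
\omega\leq\overline m(Q)+\lambda(Q),\qquad a\leq c_dA^{d-2}y(Q),\qquad
s\leq c_dA^{-1/2}y(Q)+A\lambda(Q).
\end{equation}
Let $\sigma(Q)$ be $\lambda(Q)$ plus twice the last bound. If $S\prec Q$ and
both cubes are thin, set
\[
\overline m(S)=(1-\eta_J(S))\big(\overline m(Q)+\sigma(Q)\big).
\]
Then $|f_{j+1}|\leq\overline m(S)$ on $20S$, because $1-\eta_J(S)\geq1/2$.
Otherwise set $\overline m(S)=0$. This is also a valid bound. For if $S$ is
thick then $\tau=1$ on $20S$, and if $Q$ is thick then $f$, $a$ and $s$ all
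vanish on $2Q$. The construction is complete.

Secondly, we estimate the corrections. Set
$X_j=\|k^{1/2}\overline m\|_{(j)}^2$ and $Y_j=\|k\overline m\|_{(j)}^2$. On thin
cubes $(k+k^2)(1-\eta_J)^2=\eta_J$. Summing over children by (\ref{erec}) one
obtains
\[
X_{j+1}+Y_{j+1}\leq\|k^{1/2}(\overline m+\sigma)\|_{(j)}^2
\leq X_j+\tfrac14Y_j+5\|\sigma\|_{(j)}^2 .
\]
But $\|\sigma\|_{(j)}^2\leq c_dA^{-1}Y_j+c\,\|\lambda\|_{(j)}^2$. Since $A$ is
large,
\[
X_{j+1}+Y_{j+1}\leq X_j+\tfrac12Y_j+c\,\|\lambda\|_{(j)}^2 .
\]
Now sum over $j$ and use $Y_n\leq X_n\leq2\|\eta_J^{1/2}m\|_{(n)}^2$. As
$|z_{j+1}|\leq8a+s$, it follows from (\ref{eas}) that
\begin{equation}\label{ez}
\sum_{j=n}^{J-1}\|z_{j+1}\|_{(j+1)}^2
\leq c\sum_{j=n}^{J-1}\big(Y_j+\|\lambda\|_{(j)}^2\big)
\leq c\,\|\eta_J^{1/2}m\|_{(n)}^2+c\sum_{j\geq n}\|\lambda\|_{(j)}^2 .
\end{equation}

Finally set $w=[f_J]=v+\sum_j[z_j]$. This is a divergence-free Lipschitz field
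with compact support. Every cube $Q$ of level $J$ which meets $K$ is thick, so
$f_J=0$ on $20Q$. Hence $w$ vanishes near $K$, and $w\in V(\Omega)$ by
mollification. The estimate follows from (\ref{ez}) and Lemma~\ref{lnorm} on
taking $J$ large enough, since $m$ is finitely supported and $\eta_J\to\eta$.
\end{proof}

\section{Invariance and closed loops}\label{S4}

We now prove Theorem~\ref{tmain}. As a preliminary we describe how to transport
mass between nearby cubes.

For $Q\in\cq_j$ put $\widehat\varphi_Q=\ell_j^{-d}\varphi_Q$. A {\em link} is a
pair $(Q,R)$ with $Q\in\cq_j$, $R\in\cq_j\cup\cq_{j+1}$ and
$|x_Q-x_R|\leq2\ell_j$. It is {\em horizontal} if $R\in\cq_j$ and
{\em vertical} otherwise. To each link we assign a flow $\gamma_{QR}$, of the
same level as $R$, such that
\[
\divv[\gamma_{QR}]=\widehat\varphi_Q-\widehat\varphi_R,\qquad
|\gamma_{QR}|\leq c\,\ell_j^{1-d}.
\]
For a horizontal link take the flow of strength $\ell_j^{1-d}$ along the lattice
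path from $x_Q$ to $x_R$ which changes the coordinates in order, and
antisymmetrize in $Q$ and $R$. For a vertical link write $\widehat\varphi_Q$ as
a convex combination of the $\widehat\varphi_S$ with $S\in\cq_{j+1}$ and
$x_S\in2Q$, and take the same combination of such path flows from $x_S$ to
$x_R$. If $x_Q$ and $x_R$ are within $\ell_j$ of a point $x$, then
$\gamma_{QR}$ is supported within $2\ell_j$ of $x$.

For a vector field $u$ define the flow
\begin{equation}\label{ep}
p_nu=\tfrac12\sum_{Q,R\in\cq_n}\gamma_{QR}
\int u\cdot(\varphi_Q\nabla\varphi_R-\varphi_R\nabla\varphi_Q).
\end{equation}
Then $|(p_nu)(e)|\leq c\,\ell_n^{-d}\int_{|x-e|\leq2\ell_n}|u|$. If $u$ is
constant then $p_nu$ is invariant under lattice translations, so $[p_nu]$ is
constant. Its mean is $u$, because $\int[\gamma_{QR}]=x_R-x_Q$ and
$\sum_R\varphi_R(x)\,x_R=x$. Thus $u\mapsto[p_nu]$ is local and reproduces
constants, and the Poincar\'e inequality gives
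\begin{equation}\label{eproj}
\tn{[p_nu]-u}_n\leq c\,\|\nabla u\|_2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{tmain}]
Let $u\in\widehat V(\Omega)$ and $n\geq0$. We shall find $w_n\in V(\Omega)$ with
\begin{equation}\label{egoal}
\tn{w_n-u}_n\leq c\,(1+\|\nabla u\|_2).
\end{equation}
Then $w_n\to u$ weakly in $W^{1,2}$ as $n\to\infty$. Since $V(\Omega)$ is
weakly closed this proves the theorem.

\medskip\noindent{\em Step 1. A partition of unity.}
On $\Omega$ set $\theta_j=\prod_{i\geq j}\chi_i$ for $j\geq n$, and
$\theta_{n-1}=0$. The $\theta_j$ increase with $j$ and locally equal $1$ for
large $j$. So the functions
\[
\zeta_Q=(\theta_j-\theta_{j-1})\,\varphi_Q,\qquad Q\in\cq_j,\quad j\geq n,
\]
form a locally finite, locally Lipschitz partition of unity on $\Omega$. Let
$G=\{x\in\Omega:\theta_n(x)<1\}$. For $x\in G$ let $i(x)$ be the largest $i$
with $\chi_i(x)<1$, and put $i(x)=n$ on $\Omega\setminus G$. Set
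$r(x)=\ell_{i(x)}$. By Proposition~\ref{phardy}
\begin{equation}\label{eG}
\int_G|v|^2r^{-2}\leq c\,\|\nabla v\|_2^2
\qquad\mbox{for all }v\in W^{1,2}_0(\Omega).
\end{equation}
In particular $v\mapsto v/r$ is continuous from $W^{1,2}_0(\Omega)$ into
$L_2(\Omega)$.

The probability vector $(\theta_j-\theta_{j-1})_{j\geq n}$ is an affine function
of each $\chi_i\in[0,1]$. So its derivative with respect to $\chi_i$ has
$\ell_1$-norm at most $2$. Its entries vanish for $j>i(x)+1$, and
$\nabla\chi_i=0$ almost everywhere on $\{\chi_i=1\}$. Consequently
$\sum_Q|\nabla\zeta_Q|\leq c/r$ almost everywhere. Define
\[
\phi_{QR}=u\cdot(\zeta_Q\nabla\zeta_R-\zeta_R\nabla\zeta_Q),\qquad
\Phi(Q,R)=\int_\Omega\phi_{QR}.
\]
Then $\phi_{QR}=0$ almost everywhere on $\{\zeta_Q\zeta_R=0\}$ and
\begin{equation}\label{ephi}
\sum_{Q,R}|\phi_{QR}|\leq c\,|u|/r .
\end{equation}

\medskip\noindent{\em Step 2. Zero flux and invariance.}
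The identity $-\int_\Omega v\cdot\nabla\zeta_Q=\int_\Omega\zeta_Q\divv v$ holds
for $v\in C_c^\infty(\Omega)^d$. It extends to $W^{1,2}_0(\Omega)^d$ by
(\ref{eG}). So no flux is lost at the boundary:
\[
\sum_R\Phi(Q,R)=-\int_\Omega u\cdot\nabla\zeta_Q=0 ,
\]
and the sum converges absolutely. Thus $\Phi$ is a circulation on the countable
set of cubes. We show that it is a sum of closed loops. (Compare Smirnov's
decomposition of solenoidal charges \cite{Smi}.)

Enumerate the finite oriented cycles of cubes and consider them in turn. If
what remains of $\Phi$ is positive on all edges of the current cycle, subtract
the minimum of these values times the unit circulation around the cycle. The
remainders decrease in modulus to a circulation $\Phi'$ with
$|\Phi'|\leq|\Phi|$, and there is no cycle along which $\Phi'$ is positive.

Suppose $\Phi'(Q_0,R_0)>0$. Let $E$ be the set of cubes which can be reached
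from $R_0$ along edges with $\Phi'>0$. Then $R_0\in E$ and $Q_0\notin E$. The
set $E$ is forward invariant: $\Phi'(Q,R)\leq0$ if $Q\in E$ and $R\notin E$.
Put $\psi_Q=1\wedge(2-|x_Q|/\rho)_+$, with $\rho>2$. Multiply the identity
$\sum_R\Phi'(Q,R)=0$ by $\psi_Q$ and sum over $Q\in E$. The sums converge
absolutely by (\ref{ephi}), so
\[
\sum_{Q\in E,\,R\notin E}\psi_Q\,|\Phi'(Q,R)|
=\tfrac12\sum_{Q,R\in E}(\psi_Q-\psi_R)\,\Phi'(Q,R).
\]
If $\Phi(Q,R)\neq0$ then $|\psi_Q-\psi_R|\leq2/\rho$. If also
$\psi_Q\neq\psi_R$ then $\phi_{QR}$ is supported in
$\{\rho-1\leq|x|\leq2\rho+1\}$. Hence the right hand side is at most
\[
c\,\rho^{-1}\,|\Omega\cap B_{3\rho}|^{1/2}
\Big(\int_{\Omega\setminus B_{\rho-1}}|u|^2r^{-2}\Big)^{1/2}.
\]
By (\ref{egrowth}) this tends to zero along a sequence $\rho\to\infty$.
Therefore no flux enters $E$, contrary to $\Phi'(Q_0,R_0)>0$. So $\Phi'=0$.

It follows that there are finitely supported symmetric functions $\vartheta_N$
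on the pairs of cubes, with values in $[0,1]$, such that $\vartheta_N\Phi$ is a
circulation and $\vartheta_N\to1$ pointwise. Indeed, let $\vartheta_N\Phi$ be
the sum of the first $N$ subtracted loops. On the pairs with $\Phi=0$ the
values of $\vartheta_N$ can be chosen freely.

\medskip\noindent{\em Step 3. From loops to vector fields.}
Suppose $\zeta_Q(x)\zeta_R(x)>0$, where $Q\in\cq_j$, $R\in\cq_{j'}$ and
$j\leq j'$. If $j=j'$ join $Q$ to $R$ by one horizontal link. If $j<j'$ join
them by vertical links through the cubes of levels $j+1,\ldots,j'-1$ which
contain $x$. These cubes are unique for almost all $x$. Let $\Gamma_x(Q,R)$ be
the sum of the fields $[\gamma]$ over the links used, and set
$\Gamma_x(R,Q)=-\Gamma_x(Q,R)$. Define
\[
v=\tfrac12\sum_{Q,R}\vartheta_N(Q,R)\int_\Omega\phi_{QR}(x)\,\Gamma_x(Q,R)\,dx .
\]
This is a finite linear combination of link fields. Its coefficients form a
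circulation on the graph of links, because $\vartheta_N\Phi$ is a circulation.
Hence $\divv v=0$.

Write $v=\sum_{j\geq n}[g_j]$ as follows. The flow $g_n$ collects the horizontal
links of level $n$. The flow $g_{j+1}$ collects the vertical links from level
$j$ to level $j+1$ and, if $j>n$, the images under $\Sigma$ of the horizontal
links of level $j$. Then $g_n,\ldots,g_{j+1}$ together account for all links
with an end of level at most $j$. So $\nu_{j+1}$, defined as in
Proposition~\ref{premove}, is the sum of the contributions of the vertical
links in $g_{j+1}$ at their ends of level $j+1$.

If a cube of level $j$ is used for the point $x$, then its centre is within
$\ell_j$ of $x$ and $\theta_j(x)>0$. In particular
$\dist(x,F_j)>2A\ell_j$. Both conditions of Proposition~\ref{premove} follow.

\medskip\noindent{\em Step 4. Estimates.}
A point $x$ can only contribute to $g_{j+1}$ or $\nu_{j+1}$ if it lies in
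\[
G_j=\{x\in G:\theta_j(x)>0\mbox{ and }i(x)\geq j-1\},
\]
and each pair $(Q,R)$ contributes at most one link. So (\ref{ephi}) gives
\[
\lambda(Q)\leq c\,\ell_j^{1-d}\int_{G_j\cap24Q}|u|/r,\qquad Q\in\cq_j .
\]
Set $D_i=\{x\in G:i(x)=i\}$. If $Q\in\cq_j$ and $i\geq j-1$ then
$|G_j\cap D_i\cap Q|\leq c\,4^{j-i}\ell_j^d$. This is Lemma~\ref{lsparse} for
$i>j$, and is trivial otherwise. Two applications of the Cauchy--Schwarz
inequality give
\[
\Big(\int_{G_j\cap Q}|u|/r\Big)^2
\leq c\,\ell_j^d\sum_{i\geq j-1}2^{j-i}\int_{D_i\cap Q}|u|^2r^{-2}.
\]
Now sum over $Q$ and $j$ and use (\ref{eG}). The result, uniformly in $N$, is
\begin{equation}\label{elam}
\sum_{j\geq n}\|g_{j+1}\|_{(j+1)}^2\leq c\sum_{j\geq n}\|\lambda\|_{(j)}^2
\leq c\,\|\nabla u\|_2^2 .
\end{equation}

It remains to consider $g_n$. If $Q,R\in\cq_n$ then
$\phi_{QR}=\theta_n^2\,u\cdot(\varphi_Q\nabla\varphi_R-\varphi_R\nabla\varphi_Q)$.
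Hence $|g_n(e)|\leq c\,\ell_n^{-d}\int_{|x-e|\leq2\ell_n}|u|$. Therefore
$m(Q)^2\leq c\,\ell_n^{-d}\int_{24Q}|u|^2$, and Lemma~\ref{lpoin} gives
\begin{equation}\label{em}
\|\eta^{1/2}m\|_{(n)}^2\leq c\,\|\nabla u\|_2^2 .
\end{equation}
By dominated convergence $g_n\to p_n(\theta_n^2u)$ in $\|\cdot\|_{(n)}$ as
$N\to\infty$. Moreover, since $r\leq\ell_n$,
\[
\|p_n(u-\theta_n^2u)\|_{(n)}^2\leq c\,\ell_n^{-2}\int_G|u|^2
\leq c\,\|\nabla u\|_2^2 .
\]
So for large $N$ it follows from Lemma~\ref{lnorm}, (\ref{eproj}) and
(\ref{elam}) that $\tn{v-u}_n\leq c\,(1+\|\nabla u\|_2)$. Finally
Proposition~\ref{premove}, with $\kappa=1$, together with (\ref{elam}) and
(\ref{em}), gives $w_n\in V(\Omega)$ satisfying the same bound for
$\tn{w_n-v}_n$. This proves (\ref{egoal}).
\end{proof}

\section{Stability and unbounded sets}\label{S5}

We begin this last section with the stability theorem and then examine the role
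of the growth condition.

\begin{proof}[Proof of Theorem~\ref{tstab}]
A weak limit point of a bounded sequence $u_k\in V(\Omega_k)$ is
divergence-free and lies in $W^{1,2}_0(\Omega)^d$. So it belongs to $V(\Omega)$
by Theorem~\ref{tmain}.

Next let $X$ be the space of norm limits of sequences $u_k\in V(\Omega_k)$. It
is closed, hence weakly closed. It suffices to prove that $X$ contains each
$u\in C^\infty_{c,\sigma}(\Omega)$. Since $\int u\cdot\nabla\varphi_Q=0$ for all
$Q$, the flow $g_n=p_nu$ is a circulation. Put $g_j=0$ for $j>n$. Then
$\lambda=0$ and all $\nu_j$ vanish in Proposition~\ref{premove}. If $n$ is large
there is a $\psi\in C_c^\infty(\Omega)$ which equals $1$ on the finitely many
cubes with $m(Q)\neq0$. Choose $\psi_k\in W^{1,2}_0(\Omega_k)$ converging to
$\psi$, and let $\eta^{(k)}$ be the function $\eta$ associated with $\Omega_k$.
Lemma~\ref{lpoin}, applied to $\psi_k$ with $t=1$, shows that
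$\eta^{(k)}(Q)\to0$ for each of these cubes. So Proposition~\ref{premove}
applies to $\Omega_k$ for large $k$ and gives $[p_nu]\in X$. But $[p_nu]\to u$
weakly by (\ref{eproj}). Hence $u\in X$.
\end{proof}

For a general open set the two spaces can only differ through the behaviour of
the fields at infinity.

\begin{cor}\label{clocal}
Let $\Omega$ be any open subset of $\R^d$. Then each $u\in\widehat V(\Omega)$
with bounded support belongs to $V(\Omega)$.
\end{cor}

\begin{proof}
A cut-off shows that $u\in\widehat V(\Omega\cap B_\rho)$ for large $\rho$, with
$B_\rho$ the open ball. Now apply Theorem~\ref{tmain}.
\end{proof}

The following example, of the type introduced in \cite{Hey} and \cite{LS},
shows that the exponent $2$ in (\ref{egrowth}) is optimal.

\begin{exam}
Let $d\geq3$ and $1/(d-1)<\alpha\leq1$. Set $g(x_1)=(1+x_1^2)^{\alpha/2}$ and
$\Omega=\{(x_1,x'):|x'|<g(x_1)\}$. Then $|\Omega\cap B_\rho|$ is comparable with
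$\rho^{1+\alpha(d-1)}$ for large $\rho$, and the exponent can be arbitrarily
close to $2$. Choose $\psi\in C_c^\infty(\{|y|<1\})$ on $\R^{d-1}$ with
$\int\psi=1$, and define
\[
u(x)=g^{1-d}\,\psi(x'/g)\,\big(1,\;g'\,x'/g\big).
\]
Then $\divv u=0$ and $|u|+|\nabla u|$ is bounded by a multiple of $g^{1-d}$.
Since $\int g^{1-d}\,dx_1<\infty$, a cut-off in $x_1$ shows that
$u\in\widehat V(\Omega)$. The flux of $u$ through $\Omega\cap\{x_1=0\}$ equals
$1$. But this flux is continuous on $W^{1,2}$ and vanishes on
$C^\infty_{c,\sigma}(\Omega)$. Hence $u\notin V(\Omega)$.
\end{exam}

\end{document}
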